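# Finite $N$ corrections to the density of states of real symmetric random matrices and the sharp Spielman–Teng bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real symmetric $N\times N$ matrices whose entries on and above the diagonal are independent copies of an arbitrary standardized subgaussian variable. We compute the mean number of eigenvalues in a bulk interval, including its $1/N$ correction, for intervals as short as $e^{-cN}$. This determines the sharp constant in the bound of Campos, Jenssen, Michelen and Sahasrabudhe on the smallest singular value $s_{\min}$. For symmetric sign matrices we obtain the exact analogue of the Spielman–Teng conjecture: $\mathbb P(s_{\min}\le\varepsilon/\sqrt N)\le 2\varepsilon/\pi+e^{-cN}$ for all $\varepsilon\ge0$, where $2/\pi$ is optimal. The inequality is decided by the sign of the $1/N$ correction. It holds if the fourth moment of the entries is below $5/2$, and fails if it is above.

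## 1. Introduction

How close a large random matrix comes to being singular is an old question, with roots in numerical analysis. Guided by Edelman's solution of the Gaussian case [1], Spielman and Teng [2] conjectured that an $N\times N$ matrix of independent signs satisfies
$$\mathbb P\big(s_{\min}\le\varepsilon/\sqrt N\big)\le\varepsilon+e^{-cN},\qquad\varepsilon\ge0. \tag{1}$$
This was proved up to a constant factor by Rudelson and Vershynin [3], for $\varepsilon\ge N^{-c}$ by Tao and Vu [4], and up to a factor $1+o(1)$ by Sah, Sahasrabudhe and Sawhney [5]. It has now been proved in full by He and Cheng [6], and with the optimal exponential rate by Gong [7].

Symmetric matrices, whose rows are not independent, have proved harder. Let $\zeta$ be a real variable with $\mathbb E\zeta=0$, $\mathbb E\zeta^2=1$ and $\mathbb Ee^{\zeta^2/B^2}\le2$. Let $A$ be the symmetric $N\times N$ matrix whose entries $A_{ij}$, $i\le j$, are independent copies of $\zeta$. After the works [8, 9, 10], Campos, Jenssen, Michelen and Sahasrabudhe [11] showed that
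$$\mathbb P\big(s_{\min}(A)\le\varepsilon/\sqrt N\big)\le C\varepsilon+e^{-cN}, \tag{2}$$
with an unspecified $C$. The sharp exponential rate for signs at $\varepsilon=0$ is the subject of [12]. What is the true value of $C$, and does an inequality as exact as (1) hold?

A natural guess comes from the mean density of the eigenvalues $\lambda_i$ of $H=A/\sqrt N$,
$$\rho_N(E)=\frac1N\sum_i\mathbb E\,\delta(E-\lambda_i), \tag{3}$$
which converges weakly to $\rho_{\rm sc}(E)=\sqrt{4-E^2}/2\pi$. If $\mathcal N(I)$ is the number of $\lambda_i$ in $I$, then
$$\mathbb P\big(s_{\min}(A)\le\varepsilon/\sqrt N\big)\le\mathbb E\,\mathcal N\big([-\varepsilon/N,\varepsilon/N]\big), \tag{4}$$
and replacing $\rho_N$ by $\rho_{\rm sc}$ gives $2\varepsilon/\pi$. To justify this we must control $\rho_N$ on exponentially short intervals, although it may be purely atomic. Since (4) is nearly an equality for small $\varepsilon$, we must also know the sign of $\rho_N-\rho_{\rm sc}$ there.

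Earlier results reach one of these goals at a time. Fixed energy universality [13] gives the limit of the probability in (4) for fixed $\varepsilon$. Maltsev and Schlein [14] obtained the semicircle law on arbitrarily short intervals, to leading order, for complex Hermitian matrices with smooth entry densities. Khorunzhy, Khoruzhenko and Pastur [15] found the $1/N$ correction on the macroscopic scale. Edelman, Guionnet and Péché [16] studied its local counterpart for complex matrices with a Gaussian component of order one. To our knowledge, not even the leading constant in (2) was known for discrete entries at exponentially small $\varepsilon$.

Our aim is to answer both questions. Our plan resembles that of Perret and Schehr [17], who found the $1/N$ correction for the smallest eigenvalue of complex Wishart matrices without evaluating any integral to second order. They deform the weight, derive exact relations between consecutive sizes, and insert an expansion with smooth coefficients. The relations then dictate the correction.

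No orthogonal polynomials are available here. The relation between sizes is instead a Schur complement, and the deformation adds a Gaussian component to the entries. Smoothness is also a real issue: it fails for the Gaussian unitary ensemble, whose density oscillates at order $1/N$ [18]. Most of our work goes into proving it in the real symmetric case.

## 2. Summary of main results and outline of the paper

Write $\kappa=\mathbb E\zeta^4-3$, $\chi(u)=\mathbb Ee^{iu\zeta}$, $\mathcal B_\tau=[-2+\tau,2-\tau]$ and
$$\rho_1(E)=\frac{1-E^2+\kappa\,(E^4-4E^2+2)}{2\pi\sqrt{4-E^2}}. \tag{5}$$
Fix $\tau,\nu\in(0,1)$. In (6)–(10), $N\ge N_0$, and $N_0$, $c_0$, $c$, $C$ and the implied constants depend only on $B,\tau,\nu$.

**(i) The density.** If $\zeta$, which may depend on $N$, satisfies
$$\int(1+|u|)\,|\chi(u)|\,du\le e^{c_0N}, \tag{6}$$
then $\rho_N$ is a continuous function and, uniformly for $E\in\mathcal B_\tau$,
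$$\rho_N(E)=\rho_{\rm sc}(E)+\frac1N\rho_1(E)+O(N^{-3/2+\nu}). \tag{7}$$

**(ii) Arbitrary entries.** Without assumption (6), for every interval $I\subset\mathcal B_\tau$,
$$\mathbb E\,\mathcal N(I)=\int_I\big(N\rho_{\rm sc}+\rho_1\big)\,dE+O\big(N^{-1/2+\nu}|I|+e^{-cN}\big). \tag{8}$$

**(iii) The smallest singular value.** Again without (6), put $P_N(\varepsilon)=\mathbb P(s_{\min}(A)\le\varepsilon/\sqrt N)$. For all $\varepsilon\ge0$,
$$P_N(\varepsilon)\le\frac{2\varepsilon}\pi\Big(1+\frac{2\kappa+1}{4N}+CN^{-3/2+\nu}\Big)+e^{-cN}, \tag{9}$$
and for $0\le\varepsilon\le1$,
$$P_N(\varepsilon)=\frac{2\varepsilon}\pi\Big(1+\frac{2\kappa+1}{4N}+O(N^{-3/2+\nu}+\varepsilon N^\nu)\Big)+O(e^{-cN}). \tag{10}$$

Consequently, for a fixed law with $\mathbb E\zeta^4<5/2$ there is $c>0$ such that
$$P_N(\varepsilon)\le\frac2\pi\,\varepsilon+e^{-cN}\qquad\text{for all }N\ge1,\ \varepsilon\ge0, \tag{11}$$
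and $2/\pi$ cannot be lowered. This covers random signs, for which the relative correction is $-3/(4N)$. If $\mathbb E\zeta^4>5/2$, then (11) is false for every $c>0$.

In Section 3 we remove finitely many rows and show that $\rho_N$ is determined by its Stieltjes transform slightly below the scale $1/N$. In Section 4 we express this transform through matrices with a Gaussian component, for which there is an exact triple integral. Section 5 analyzes the integral and proves (7). Section 6 deduces (8)–(11). Two computations are left to the appendices.

## 3. Relations between matrices of different sizes

Fix $0<\delta\le10^{-3}$, and assume (6) until Section 6. Constants may depend on $B,\tau,\delta$, and $N$ is large. We write $O(N^{-\infty})$ for a quantity smaller than every power of $N$. An event is *overwhelming* if its complement has probability $O(N^{-\infty})$.

Set $G(z)=(H-z)^{-1}$, $m_N=N^{-1}\operatorname{Tr}G$ and $\bar m=\mathbb Em_N$. Let $m$ be the Stieltjes transform of $\rho_{\rm sc}$, so that $m^2+zm+1=0$. We continue $m$ analytically from above across $(-2,2)$.

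With $\ell=\lceil10/\delta\rceil$ and $a_j=(-1)^{j-1}\binom\ell j$, the usual bound on an $\ell$-th difference gives the extrapolation formula
$$\Big|F(0)-\sum_{j=1}^\ell a_jF(jh)\Big|\le h^\ell\sup_{[0,\ell h]}|F^{(\ell)}|. \tag{12}$$

### 3.1. Quoted results and the Schur complement

We use the Berry–Esseen and Hanson–Wright [19] inequalities, the bound $\mathbb P(\|H\|>C)\le e^{-N}$, and three further results.

**(R1) Local law [20].** Let a real symmetric matrix have independent centered entries which are uniformly subgaussian after multiplication by $\sqrt N$. Suppose the variances are of order $1/N$ and sum to one along each row. For every $\delta>0$, with overwhelming probability, all coordinates of all unit eigenvectors are at most $N^{\delta-1/2}$ in modulus, and
$$\sup_x\Big|\mathcal N((-\infty,x])-N\!\int_{-\infty}^x\!\rho_{\rm sc}\Big|\le N^\delta,\qquad\max_j|G_{jj}(z)-m(z)|\le\frac{N^\delta}{\sqrt{N\operatorname{Im}z}}. \tag{13}$$
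The second bound is for $|\operatorname{Re}z|\le2$ and $N^{\delta-1}\le\operatorname{Im}z\le1$. The first gives $N|m_N-m|\le\pi N^\delta/\operatorname{Im}z$ in the whole upper half-plane.

In the next two statements $A'$ is the $n\times n$ version of $A$, and all constants depend only on $B$.

**(R2) Absence of arithmetic structure [11, Theorem 4.3].** There are $\alpha,\gamma,\mu,c_\Sigma,c>0$ with the following property. For a unit vector $x\in\mathbb R^J$ put
$$\operatorname{LCD}(x)=\inf\big\{\phi>0:\operatorname{dist}(\phi x,\mathbb Z^J)\le\min(\gamma\phi,\sqrt{\alpha n})\big\}. \tag{14}$$
Call a unit vector $v\in\mathbb R^n$ *structured* if $\operatorname{LCD}(v_J/|v_J|)\le e^{c_\Sigma n}$ for some set $J$ with $|J|\ge(1-2\mu)n$. For each fixed unit vector $w$, the probability that $A'v=sv+s'w$ for some structured $v$ and some $|s|,|s'|\le4\sqrt n$ is at most $2e^{-cn}$.

**(R3) Incompressibility [10, Proposition 4.2].** Fix $W\ne0$ and $|s|\le4\sqrt n$. With probability $1-O(e^{-cn})$, every solution of $(A'-s)x=W$ satisfies $|x_J|\ge c_1|x|$ whenever $|J|\ge(1-c_1)n$. This is the cited proposition applied to $A'-s$, conditionally on the diagonal.

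Now fix an integer $L$, put $n=N-L$, and write
$$H=\begin{pmatrix}H_L&X^T/\sqrt N\\X/\sqrt N&M\end{pmatrix},\qquad S=H_L-E-X^T\Gamma X,\qquad\Gamma=\frac{(M-E)^{-1}}N, \tag{15}$$
where $X$ is $n\times L$. Up to a dilation by $1+O(1/N)$, the minor $M$ is a matrix of the same kind as $H$. All our estimates therefore apply to it too.

Take $L=1$, and let $p$ be the density of $H_{11}$. The spectral measure $\mu_1$ of $H$ at the first basis vector has an atom of mass $1/|S'(E)|$ at each zero of $S(E)$. Change variables from $H_{11}$ to $E$ between consecutive poles of $S$. This shows that $\mathbb E[\mu_1\mid M]$ has density
$$\rho(E\mid M)=\mathbb E\big[p(E+X^T\Gamma X)\mid M\big]=\frac1{2\pi}\int\mathbb E\big[e^{i\theta S}\mid M\big]\,d\theta, \tag{16}$$
which is Wegner's formula [21]. By exchangeability, $\rho_N(E)=\mathbb E\rho(E\mid M)$. In particular $\rho_N\le\sqrt Ne^{c_0N}$, and $\rho_N$ is continuous by dominated convergence.

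### 3.2. Decay of the characteristic function

For a real symmetric $L\times L$ matrix $\Theta$, let $|\Theta|$ be the largest modulus of an entry. We show that if $c_0$ is small in terms of $B$ and $L$, then for every $\delta>0$, uniformly in $E\in\mathcal B_\tau$,
$$\int_{|\Theta|\ge N^\delta}\mathbb E\,\Big|\mathbb E\big[e^{i\operatorname{Tr}\Theta S}\mid M\big]\Big|\,d\Theta=O(N^{-\infty}). \tag{17}$$
The decoupling used below is standard in this subject [8, 10, 11].

Let $\psi(\Theta)=\mathbb E\,|\mathbb E[e^{-i\operatorname{Tr}\Theta X^T\Gamma X}\mid M]|$, and choose an entry $\theta=\Theta_{ab}$ with $|\theta|=|\Theta|$. Split $\{1,\dots,n\}$ into fixed sets $J_0$ and $J$, with $|J_0|=\lfloor\min(\mu,c_1)n\rfloor$.

Condition on everything except the restriction $U$ of column $a$ of $X$ to $J$ and the restriction $V$ of column $b$ to $J_0$. The phase takes the form $f_1(U)+f_2(V)-2\theta U^T\Gamma V$. Apply the Cauchy–Schwarz inequality in $U$, and set $W=V-V'$, where $V'$ is an independent copy of $V$. This gives
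$$\psi(\Theta)^2\le\mathbb E\prod_{j\in J}\big|\chi\big(2\theta(\Gamma W)_j\big)\big|. \tag{18}$$

Put $A'=\sqrt NM$, $s=\sqrt NE$ and $v=\Gamma W/|\Gamma W|$, and assume $c_0\le c_\Sigma/6$. The following four statements hold outside an event of probability $e^{-cN}$, where $c$ depends only on $B$.

1. We have $cN\le|W|^2\le CN$, $\|M\|\le C$ and $|A'W|\le2\sqrt n\,|W|$. The last bound follows from Hanson–Wright. Indeed, for a unit vector $w$, $|A'w|^2$ is a quadratic form in the entries with trace $n$ and norm at most $2$.
2. We have $\|\Gamma\|\le e^{c_\Sigma N/3}$, by the bound on the density that follows (16).
3. We have $|v_J|\ge c_1$, by (R3).
4. The vector $v$ is not structured, by (R2). To see that (R2) applies, note that $A'v=sv+s'W/|W|$, where by Cauchy–Schwarz
$$|s'|=\frac{|W|}{|(A'-s)^{-1}W|}\le\frac{|(A'-s)W|}{|W|}\le4\sqrt n.$$

Let $\bar\zeta$ be the difference of two independent copies of $\zeta$. Then $|\chi(u)|\le\exp(-\frac12\mathbb E[1-\cos u\bar\zeta])$ and $\mathbb P(1\le|\bar\zeta|\le C)\ge c$. Hence, when the four statements hold and $|\theta|\le e^{c_\Sigma N/3}$, the product in (18) is at most
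$$\exp\Big(-c\min_{1\le r\le C}\operatorname{dist}^2\big(r\theta(\Gamma W)_J/\pi,\mathbb Z^J\big)\Big)\le\exp\big(-c\min(\theta^2|\Gamma W|^2,N)\big). \tag{19}$$

Statement 1 gives $|\Gamma W|^2\ge c/N$. So for some $c_*=c_*(B)\in(0,c_\Sigma/3]$,
$$\psi(\Theta)\le e^{-c_*N}(1+|\Theta|)\qquad\text{whenever }|\Theta|\ge N.$$
This bound is trivial for $|\Theta|\ge e^{c_*N}$. The integrand of (17) equals $|\mathbb Ee^{i\operatorname{Tr}\Theta H_L}|\,\psi(\Theta)$. By (6), the region $|\Theta|\ge N$ contributes at most $e^{-c_*N}(CNe^{c_0N})^{L^2}$. This is exponentially small if $c_0\le c_*/(2L^2)$.

For $N^\delta\le|\Theta|\le N$, let $\eta=N^{\delta/2-1}$ and $Q=\operatorname{Im}(M-E-i\eta)^{-1}$. Then
$$|\Gamma W|^2\ge\frac{W^TQW}{N^2\eta}.$$
We have $0\le Q\le1/\eta$, and $\sum_{j\in J_0}Q_{jj}\ge cN$ with overwhelming probability by (R1). Hanson–Wright then gives $W^TQW\ge cN$ with overwhelming probability. Thus $\theta^2|\Gamma W|^2\ge cN^\delta$, and (19) yields $\psi(\Theta)=O(N^{-\infty})$. This region has polynomial volume, so (17) follows.

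### 3.3. Removing one row

By (16) and (17), $\rho(E\mid M)$ is at most $N^\delta$ plus a nonnegative term of mean $O(N^{-\infty})$. Let $I\subset\mathcal B_\tau$, and let $\mathcal N_M$ count the eigenvalues of $M$. Exchangeability and interlacing give
$$\begin{aligned}\mathbb E[\mathcal N(I);\mathcal N(I)\ge k]&\le N\,\mathbb E[\mu_1(I);\mathcal N_M(I)\ge k-1]\\&\le N|I|\,\big(N^\delta\,\mathbb P(\mathcal N_M(I)\ge k-1)+O(N^{-\infty})\big).\end{aligned}$$
Iterating, we get an estimate of Minami type [22]. For each fixed $k\ge1$ and every $\delta>0$,
$$\mathbb E[\mathcal N(I);\mathcal N(I)\ge k]\le(N^{1+\delta}|I|)^k+|I|\,O(N^{-\infty}). \tag{20}$$

Next let $|E-E'|\le N^{-15}$. By (20), $M$ has an eigenvalue within $N^{-5}$ of $E$ with probability $O(N^{\delta-4})$. Otherwise $|S(E)-S(E')|\le CN^{-5}(1+|X|^2/N)$. By (17), only $|\theta|\le N^\delta$ matters in (16). Therefore
$$|\rho_N(E)-\rho_N(E')|\le N^{-3}\qquad\text{for }E,E'\in\mathcal B_\tau,\ |E-E'|\le N^{-15}. \tag{21}$$

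### 3.4. Removing several rows

Taking $L$ large, we now prove that
$$\rho_N(E)=\frac1\pi\sum_{j=1}^\ell a_j\operatorname{Im}\bar m(E+ij\eta_0)+O(N^{-3}),\qquad\eta_0=N^{-1-2\delta}. \tag{22}$$
The idea is that (17) lets us average the corner $H_L$ against an analytic kernel. The corner can then be moved into the complex plane.

Put $R=N^{\delta/20}$, $k=\lceil2800/\delta\rceil$ and $L=2k$. This choice fixes $c_0$. For a real symmetric $L\times L$ matrix $Z$, let $H_Z$ be $H$ with $H_L$ replaced by $H_L+Z-i/R$. Let $\Omega$ be the event that
$$\|(H_Z-E)^{-1}\|\le N^{1+\delta}\qquad\text{for all }E\in\mathcal B_{\tau/2},\ \|Z\|\le1. \tag{23}$$
Appendix A shows that $\mathbb P(\Omega^c)\le N^{-64}$.

Let $F(E)=\mathbb E\,\mathcal N((-\infty,E))$, and let $n_-$ count negative eigenvalues. Inertia is additive under Schur complements, so
$$F(E)=\mathbb E\,n_-(M-E)+\mathbb E\,n_-(S).$$

Let $K$ be the kernel whose Fourier transform is $\varphi_0(\Theta/R)$. Here $\varphi_0$ is a fixed smooth, real, even, compactly supported function equal to $1$ for $|\Theta|\le1$. By (17), the density $p_S$ of $S$ satisfies $\|p_S-p_S*K\|_\infty=O(N^{-\infty})$. By (20), $\mathbb P(\|S\|>N^b)\le N^{2-b}$ for each fixed $b>2$.

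Splitting at $\|S\|=2N^b$, with $b$ arbitrarily large, gives $\|p_S-p_S*K\|_1=O(N^{-\infty})$. Hence
$$\mathbb E\,n_-(S)=\mathbb E\int n_-(S+Z)K(Z)\,dZ+O(N^{-\infty}).$$

Take the logarithm with its cut on the positive imaginary axis, so that $n_-(S+Z)=-\pi^{-1}\operatorname{Im}\operatorname{Tr}\log(S+Z)$. The kernel $K$ is entire and decays rapidly in horizontal strips. We may therefore shift the scalar part of $Z$ by $-i/R$. The shifted kernel has integral $1$ and bounded $L^1$ norm, and its $L^1$ mass in $\|Z\|>1$ is $O(N^{-\infty})$. Moreover,
$$\operatorname{Tr}\log(M-E)+\operatorname{Tr}\log(S+Z-i/R)=\operatorname{Tr}\log(H_Z-E).$$
The branches agree by continuity from $E+i\infty$. We obtain
$$F(E)=-\frac1\pi\operatorname{Im}\,\mathbb E\int\operatorname{Tr}\log(H_Z-E)\,K(Z-i/R)\,dZ+O(N^{-\infty}). \tag{24}$$

By the preceding identity and (20), the trace in (24) has $L^2$ norm at most $CN^{3/2}\log(2+\|Z\|)$. Let $\tilde F$ be the main term of (24), restricted to $\Omega$ and to $\|Z\|\le1$. Cauchy–Schwarz and (23) give, on $\mathcal B_{\tau/2}$,
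$$|F-\tilde F|\le N^{-30},\qquad|\tilde F^{(j)}|\le C_jN^{1+j(1+\delta)}. \tag{25}$$
Comparing difference quotients of step $N^{-15}$ and using (21), we find $\tilde F'(E)=N\rho_N(E)+O(N^{-2})$ on $\mathcal B_\tau$.

Finally, $N\bar m(z)=\int F(x)(x-z)^{-2}dx$. Let $\varphi$ be a smooth cutoff supported in $\mathcal B_{\tau/2}$ and equal to $1$ near $\mathcal B_\tau$. Replace $F$ in this integral by $\varphi\tilde F+(1-\varphi)F$, and call the result $\Xi(z)$. The error is $O(N^{-30}/\operatorname{Im}z)$.

The function $\eta\mapsto\Xi(E+i\eta)$ is smooth on $[0,1]$, and $\operatorname{Im}\Xi(E+i0)=\pi\tilde F'(E)$. After integration by parts, its $\ell$-th derivative is bounded by
$$C\big(N+\|(\varphi\tilde F)^{(\ell+2)}\|_\infty\big)\le CN^{1+(\ell+2)(1+\delta)}.$$
Formula (12) with $h=\eta_0$ therefore has error $O(N^{3+2\delta-\ell\delta})$, and (22) follows.

## 4. A Gaussian deformation and an exact formula for finite $N$

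### 4.1. Extrapolation in the deformation parameter

We now trade $\zeta$ for laws with a Gaussian component. This step combines (12) with the comparison method of [23, 24]. It plays the role of the reverse heat flow of [25], but does not use smoothness of the entry law.

For $0\le t\le1/4$, let $\zeta'_t$ have the law of $\zeta$ with probability $1-t$. With probability $t$, let it have the centered two-point law supported on the roots of $x^2=b(t)x+1$, where
$$b(t)=\mathbb E\zeta^3\;\frac{(1-2t)^{-3/2}-1+t}{t}.$$
That law has variance $1$ and third moment $b(t)$, and $b$ is smooth at $0$. With $g$ an independent standard Gaussian, set
$$\zeta_t=\sqrt{1-2t}\,\zeta_t'+\sqrt{2t}\,g .$$
These variables are uniformly subgaussian, $\zeta_0=\zeta$, and their first three moments do not depend on $t$.

Let $f$ have bounded derivatives, and subtract its cubic Taylor polynomial at $0$. This does not change $\partial_t^j\mathbb Ef(\zeta_t)$ for $j\ge1$. By the heat equation, each derivative in $t$ costs at most two derivatives of $f$. Hence
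$$|\partial_t^j\,\mathbb Ef(\zeta_t)|\le C_j\max_{4\le r\le4+2j}\ \sup_x\,e^{-cx^2}|f^{(r)}(x)|. \tag{26}$$

Let $\bar m_t$ be $\bar m$ for the law $\zeta_t$, and suppose $\operatorname{Im}z\ge\eta_0$. By Leibniz's rule, $\partial_t^\ell\bar m_t$ is a sum of terms in which the derivatives fall on $q\le\ell$ distinct entries. There are $O(N^{2q})$ terms for each $q$.

Apply (26) to each of these entries. The term is then controlled by derivatives of $m_N$ with respect to entries of $A$, of total order $r$ with $4q\le r\le6\ell$. Such a derivative is at most $CN^{-r/2}\max_{i,j}|G_{ij}|^{r+1}$.

By the spectral decomposition and (R1), $\max|G_{ij}|\le N^{3\delta}$ with overwhelming probability. By the resolvent series, this persists up to a factor $2$ when the $q$ entries are given arbitrary values in $[-\log N,\log N]$. Larger values and the exceptional event contribute $O(N^{-\infty})$, because $\|G\|\le1/\eta_0$ always.

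Thus $|\partial_t^\ell\bar m_t|\le CN^{21\delta\ell}$, and (12) yields
$$\bar m(z)=\sum_{j=1}^\ell a_j\,\bar m_{jt_0}(z)+O(N^{-10}),\qquad t_0=N^{-22\delta},\quad\operatorname{Im}z\ge\eta_0. \tag{27}$$

### 4.2. A triple integral

For the law $\zeta_t$ we can write $H=D+V$ with $D$ and $V$ independent. Here $V$ is a Gaussian orthogonal matrix, with variance $\sigma^2=t/N$ off the diagonal and $2\sigma^2$ on it. The corresponding variances of $D$ are $(1-t)/N$ and $(1-2t)/N$.

Let $d_j$ be the eigenvalues of $D$, and define
$$f(x)=\frac{(x-z)^2}{2\sigma^2}+\sum_j\log(x-d_j),$$
$$\mathcal J=\prod_{a=1}^2\Big(1-\sum_j\frac{\sigma^2}{(u-d_j)(x_a-d_j)}\Big)-\sum_j\frac{\sigma^4}{(u-d_j)^2(x_1-d_j)(x_2-d_j)},$$
now with the principal logarithm. For $\operatorname{Im}z>0$ and any $\omega$ with $\operatorname{Im}\omega>0$,
$$\mathbb E[m_N(z)\mid D]=c_2\int_{\mathbb R^3}\frac{u-z}{t}\,\mathcal J\,\Psi\,ds_0\,ds_1\,ds_2,\qquad\Psi=|s_1-s_2|\,e^{f(u)-\frac12f(x_1)-\frac12f(x_2)}. \tag{28}$$
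Here $u=\omega+i\sigma s_0$, $x_a=\omega+\sigma s_a$, and $c_2$ is an absolute constant. Formulas of this kind come from the supersymmetry method [26, 18]. Appendix B gives an elementary derivation.

## 5. Large $N$ limit in the bulk: semicircle law and first correction

We first show that (28) continues analytically across the real axis, up to an error much smaller than $1/N$. The correction can then be identified away from the axis.

### 5.1. The two saddle points

Fix $E\in\mathcal B_\tau$ and $t\in[t_0,\ell t_0]$. Let $\mathcal D$ be the disc $|z-E|<ct_0$, with $c$ small. For $z\in\mathcal D$ choose
$$\omega=z+t\,m(z),$$
so that $\operatorname{Im}\omega$ is of order $t$. Let $m^*$ be the Stieltjes transform of the semicircle law of variance $1-t$. Since $(1-t)m^2+\omega m+1=0$, we have $m^*(\omega)=m(z)$.

Apply (R1) to a multiple of $D$. On an overwhelming event, to which we restrict,
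$$f'(x)=\frac{x-z-t\,m^*(x)}{\sigma^2}+O\Big(\frac{N^\delta}{\operatorname{Im}x}\Big)\qquad\text{for all }\operatorname{Im}x>0 .$$
The numerator vanishes at $\omega$. Its derivative is $1+O(\sqrt t)$ on the horizontal line through $\omega$ and on the upper half of the vertical one. Also $\sigma N^\delta/t\to0$. Integrating, we obtain
$$\operatorname{Re}[f(x_a)-f(\omega)]\ge\frac{s_a^2}4-C,\qquad\operatorname{Re}[f(u)-f(\omega)]\le-\frac{s_0^2}4+C\quad(\operatorname{Im}u\ge1/N). \tag{29}$$
When $\operatorname{Im}u\le\frac12\operatorname{Im}\omega$, the integrated error $O(N^\delta\log N)$ is absorbed because $s_0^2\ge cNt$.

For $\eta=\operatorname{Im}z>0$, reflection handles the lower half of the vertical line:
$$\operatorname{Re}f(\bar u)=\operatorname{Re}f(u)-\frac{2\eta\operatorname{Im}u}{\sigma^2},\qquad f'(\bar u)=\overline{f'(u)}-\frac{2i\eta}{\sigma^2}. \tag{30}$$
If $|\operatorname{Im}x|\ge\frac12\operatorname{Im}\omega$, then $\sum_j|x-d_j|^{-2}\le CN/t$. So $|\mathcal J|\le C$ whenever $|\operatorname{Im}u|\ge\frac12\operatorname{Im}\omega$. We cut the $u$-line into three parts.

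**Middle part, $|\operatorname{Im}u|\le\frac12\operatorname{Im}\omega$.** The product $\mathcal J\det(u-D)$ is a sum of $O(N^2)$ terms. Each is a bounded coefficient times $\det(u-D)$ with at most two factors removed. Raising $|\operatorname{Im}u|$ to $1/N$, if necessary, only increases the remaining factors, and it changes the Gaussian factor by $O(1)$. By (29) and (30), this part is $O(N^Ce^{-cNt})$.

**Upper part.** By (29) we may restrict to $|s_0|,|s_1|,|s_2|\le\log N$, with error $O(N^{-\infty})$. On this fixed cube the integrand is analytic in $z$ throughout $\mathcal D$, including its lower half, since $\omega$ stays in the upper half-plane. By (29), its integral is bounded by a constant.

**Lower part.** This contains the saddle point near $\bar\omega$, which produces the oscillations of the density. Its terms of order $1/(Nt)$ cancel, as we now show. Put
$$p=f'(u),\qquad q_a=f'(x_a),\qquad r_a=\frac1{u-x_a},\qquad b=(u-z)r_1r_2 .$$
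The two factors in the product defining $\mathcal J$ equal $\sigma^2r_a(p-q_a)$. Its last term, including the sign, is $\sigma^4$ times the divided difference $f'[u,u,x_1,x_2]$. Expanding the latter gives
$$(u-z)\mathcal J=\sigma^4b\,\Big\{(p-q_1)(p-q_2)+f''(u)+\frac{q_1-q_2}{x_1-x_2}-\sum_{a=1}^2r_a(p-q_a)\Big\}. \tag{31}$$

With $\partial=\partial_u+2\partial_{x_1}$ we have $\partial\Psi=\big(p-q_1+2/(x_1-x_2)\big)\Psi$. Integrate by parts against $b(p-q_2)$, and symmetrize the term containing $1/(x_1-x_2)$ under $x_1\leftrightarrow x_2$. Up to a boundary term of size $O(N^Ce^{-cNt})$,
$$\int b(p-q_1)(p-q_2)\Psi=-\int\Big\{bf''(u)+b\,\frac{q_1-q_2}{x_1-x_2}+(p-q_2)\,\partial b\Big\}\Psi .$$
The second and third terms of (31) are thus cancelled. What remains of the lower part is
$$-\frac{c_2\sigma^4}t\int\Big\{(p-q_2)\,\partial b+b\sum_ar_a(p-q_a)\Big\}\Psi .$$

Write $\bar u=\omega+i\sigma s$. On this part of the contour,
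$$|\partial b|+|br_a|\le\frac{C(1+|s|)}{t^2},\qquad|q_a|\le\frac{C(1+|s_a|)}\sigma,\qquad|p|\le\frac{C(1+|s|)}\sigma+\frac{2\eta}{\sigma^2}.$$
By (30), the term $\eta/\sigma^2$ comes with a factor $e^{-ct\eta/\sigma^2}$, and their product is $O(1/t)$. The lower part is therefore $O(\sigma^3/t^3)=O((Nt)^{-3/2})$.

Now average over $D$ and apply (27). The exceptional event is negligible because $|m_N|\le1/\eta_0$. We obtain a function $\mathcal U$, analytic and bounded by a constant in $\mathcal D$, such that
$$\bar m(z)=\mathcal U(z)+O(N^{-3/2+33\delta}),\qquad z\in\mathcal D,\ \operatorname{Im}z\ge\eta_0. \tag{32}$$

### 5.2. Identification of the correction

Take $z=E+i\eta$ with $\eta$ of order $\eta_1=N^{-23\delta}$. Following [15], start from
$$1+z\bar m=\frac1N\sum_{i,j}\mathbb E\,H_{ij}G_{ji},$$
and expand each term in the cumulants of $H_{ij}$ up to the fourth. Since $\|G\|\le1/\eta$, the total remainder is $O(N^{-3/2}\eta^{-5})$.

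The third cumulant contributes $O(N^{-3/2}\eta^{-3})$, because
$$\Big|\sum_{i,j}G_{ii}G_{ij}G_{jj}\Big|+\sum_{i,j}|G_{ij}|^3\le2N\eta^{-3}.$$
For the fourth cumulant, the third derivative of $G_{ji}$ with $i\ne j$ is $-6G_{ii}^2G_{jj}^2$ plus multiples of $G_{ij}^2$. These multiples and the diagonal terms contribute $O(N^{-2}\eta^{-4})$. Thus
$$1+z\bar m=-\mathbb Em_N^2-\frac{\mathbb Em_N'}N+\frac1{N^2}\sum_i\mathbb EG_{ii}^2-\frac\kappa{N^3}\,\mathbb E\Big(\sum_iG_{ii}^2\Big)^2+O(N^{-3/2}\eta^{-5}).$$

Insert (R1), using Cauchy's formula for $m_N'$. Since $|z+2m|\ge c$ in the bulk,
$$\bar m=m+\frac{m_1}N+O(N^{-3/2+116\delta}),\qquad m_1=\frac{m^2-m'-\kappa m^4}{z+2m}. \tag{33}$$

The function $\Delta=\mathcal U-m-m_1/N$ is analytic and bounded in $\mathcal D$. On $|z-E|\le\ell\eta_1$, it differs from its Taylor polynomial of degree $\ell-1$ by $O((\eta_1/t_0)^\ell)=O(N^{-10})$. By (32) and (33), this polynomial is $O(N^{-3/2+116\delta})$ at the $\ell$ points $E+ij\eta_1$, $1\le j\le\ell$. Lagrange interpolation extends the bound to all of $|z-E|\le\ell\eta_1$.

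By (32), formula (33) therefore holds at the points $E+ij\eta_0$ as well. Insert it in (22), and apply (12) to the analytic function $m+m_1/N$. We get
$$\rho_N(E)=\frac1\pi\operatorname{Im}\Big(m(E)+\frac{m_1(E)}N\Big)+O(N^{-3/2+116\delta}).$$

For $E=2\cos\phi$ with $0<\phi<\pi$, we have $m=-e^{-i\phi}$, $E+2m=2i\sin\phi$ and $\operatorname{Re}m'=-1/2$. Hence
$$\frac1\pi\operatorname{Im}m_1(E)=\frac{-1-2\cos2\phi+2\kappa\cos4\phi}{4\pi\sin\phi}=\rho_1(E).$$
Choosing $116\delta\le\nu$ proves (7).

## 6. Large $N$ limit at the origin: the smallest singular value

We first remove assumption (6). Given any $\zeta$, put
$$\tilde\zeta=\sqrt{1-h^2}\,\zeta+hg .$$
Its subgaussian constant is bounded in terms of $B$, uniformly in $h\le1$. Take the corresponding $c_0$, and set $h=e^{-c_0N/3}$. Then $\tilde\zeta$ satisfies (6), and its fourth cumulant is $(1-h^2)^2\kappa$.

In the natural coupling, $\|\tilde H-H\|\le Ch$ with probability $1-O(e^{-N})$. On this event, $\mathcal N(I)$ lies between the numbers of eigenvalues of $\tilde H$ in $I$ shrunk by $Ch$ and in $I$ enlarged by $Ch$. Integrating (7) over these two intervals proves (8).

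At the origin, $\rho_{\rm sc}(0)=1/\pi$ and $\rho_1(0)=(2\kappa+1)/4\pi$. Both functions are even. So (4) and (8) give (9) for $\varepsilon\le2$. For $\varepsilon>2$, the right side of (9) exceeds $1$.

For the lower bound, apply to $\tilde H$ and the shrunk interval the inequality
$$\mathbb P(\mathcal N(I)\ge1)\ge\mathbb E\,\mathcal N(I)-\mathbb E[\mathcal N(I);\mathcal N(I)\ge2].$$
By (20), the last term is $O(\varepsilon^2N^{2\delta})+\varepsilon\,O(N^{-\infty})$. This proves (10).

Suppose $\mathbb E\zeta^4<5/2$, that is, $2\kappa+1<0$. Then (9) with $\nu=1/4$ gives (11) for all large $N$.

For each remaining $N$, $\det A$ is a nonzero multi-affine function of the diagonal entries, so $P_N(0)<1$. Since $P_N$ is right-continuous, $\sup_\varepsilon\,(P_N(\varepsilon)-2\varepsilon/\pi)<1$. Decreasing $c$ therefore covers these finitely many $N$.

Finally, (10) with $\nu=1/4$ and $\varepsilon=N^{-2}$ gives
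$$P_N(\varepsilon)=\frac{2\varepsilon}\pi\Big(1+\frac{2\kappa+1}{4N}+O(N^{-5/4})\Big).$$
Hence $2/\pi$ is optimal, and (11) fails for large $N$ when $\mathbb E\zeta^4>5/2$.

## 7. Conclusion

For real symmetric matrices, the macroscopic $1/N$ correction to the semicircle law remains valid on exponentially short bulk intervals, even when the entries are discrete. At the origin it gives the sharp form of (2), and the exact Spielman–Teng inequality for symmetric sign matrices.

The argument does not decide (11) when $\mathbb E\zeta^4=5/2$, which would require the next correction. It gives no useful value for the rate $c$. We have also required the diagonal entries to have the same law as the others, because this is the setting of (R2).

## Appendix A. Proof of the resolvent bound (23)

In scattering language, $H_Z$ describes a system with $L$ open channels, for which narrow resonances become rare as $L$ grows [27]. We need a version of this fact for general entries.

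Let $\mu_j$ and $v_j$ be the eigenvalues and eigenvectors of $M$, and put $x=X/\sqrt N$. Let $\Pi$ be the spectral projection of $M$ on the window $|\mu-E|\le1/(NR)$, and set $G_1=(M-E)^{-1}(1-\Pi)$.

With overwhelming probability, all of the following hold:

- $\|H_L\|\le1$;
- $\|v_j\|_\infty\le N^{-1/3}$ and $|X^Tv_j|\le\log N$ for all $j$;
- every interval $I$ contains at most $N|I|+2R^{1/5}$ of the $\mu_j$.

Dyadic summation then gives, for all $E\in\mathcal B_{\tau/2}$,
$$\|G_1\|\le NR,\qquad\|G_1x\|\le\sqrt N\,R^2,\qquad\|x^TG_1x\|\le R^2. \tag{A.1}$$

Each window lies in one of $O(N^2)$ fixed intervals of length $4/(NR)$. Apply (20) to these, with $\delta/40$ in place of $\delta$. Outside an event of probability $O(N^2R^{-k/2})=O(N^{-68})$, every projection $\Pi$ has rank at most $k$.

Suppose that (23) fails. Then some unit vector $(u,v)\in\mathbb C^L\times\mathbb C^n$ satisfies
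$$(H_L+Z-i/R-E)u+x^Tv=y_1,\qquad xu+(M-E)v=y_2,\qquad|(y_1,y_2)|\le\frac1{NR^{20}}.$$
Take the scalar product with $(u,v)$. Its imaginary part gives $|u|\le N^{-1/2}R^{-9}$. The first equation then gives $|x^Tv|\le CN^{-1/2}R^{-9}$.

The second equation gives $(1-\Pi)v=G_1(y_2-xu)$. By (A.1),
$$|(1-\Pi)v|\le2R^{-7},\qquad|x^T(1-\Pi)v|\le2N^{-1/2}R^{-7}.$$
Therefore $|\Pi v|\ge1/2$ and $|X^T\Pi v|\le CR^{-7}$. Taking the real or imaginary part, we find a real unit vector $w$ with $|X^Tw|\le CR^{-7}$, lying in the span of $k$ consecutive eigenvectors of $M$.

Given $M$, there are at most $N$ such spans. The unit sphere of each has an $R^{-7}$-net with at most $(3R^7)^k$ points. Since $X^T$ has norm $O(\log N)$ on each span, some net point $w'$ satisfies $|X^Tw'|\le R^{-6}$.

The $L=2k$ columns of $X$ are independent of each other and of $M$, and $\|w'\|_\infty\le CN^{-1/3}$. By Berry–Esseen, a given net point has this property with probability at most $(CR^{-6})^{2k}$. The union bound gives $O(NR^{-5k})$. Altogether, $\mathbb P(\Omega^c)\le N^{-64}$.

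## Appendix B. Derivation of the triple integral (28)

We use two Gaussian identities. For real symmetric $Q$, complex symmetric $Y$ and a polynomial $F$,
$$\mathbb E\big[e^{-\frac i2\operatorname{Tr}VQ}F(V)\big]=e^{-\frac{\sigma^2}4\operatorname{Tr}Q^2}\,\mathbb EF(V-i\sigma^2Q),\qquad\mathbb E\det(Y-V)=\mathbb E\det(Y+i\sigma s_0), \tag{B.1}$$
where $s_0$ is a standard Gaussian.

The first identity follows by completing the square. In the second, both sides are orthogonally invariant polynomials in $Y$. For diagonal $Y$, both equal $\sum_j(-\sigma^2)^j(2j-1)!!\,e_{N-2j}(Y)$, where the $e_r$ are the elementary symmetric polynomials.

For $\operatorname{Im}z>0$, integration over real $N\times2$ matrices $\Phi$ gives
$$\frac1{\det(z-H)}=(2\pi i)^{-N}\int e^{\frac i2\operatorname{Tr}\Phi^T(z-H)\Phi}\,d\Phi .$$
Multiply by $\det(w-H)$ and apply (B.1) with $Q=\Phi\Phi^T$. Writing $u=w+i\sigma s_0$, we get
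$$\mathbb E_V\frac{\det(w-H)}{\det(z-H)}=(2\pi i)^{-N}\,\mathbb E\int e^{\frac i2\operatorname{Tr}\Phi^T(z-D)\Phi-\frac{\sigma^2}4\operatorname{Tr}(\Phi^T\Phi)^2}\det(u-D+i\sigma^2\Phi\Phi^T)\,d\Phi .$$

The quartic factor equals $\mathbb E\exp(\frac{i\sigma}2\operatorname{Tr}T\Phi^T\Phi)$, where $T$ is a $2\times2$ Gaussian orthogonal matrix with off-diagonal variance $1$. Its eigenvalues have density proportional to $|s_1-s_2|e^{-(s_1^2+s_2^2)/4}$.

Rotate $\Phi$ to diagonalize $T$, and put $x_a=z+\sigma s_a$. The columns $\phi_1,\phi_2$ of $\Phi$ now carry independent Gaussian weights with covariances $i(x_a-D)^{-1}$. With $Y=(u-D)^{-1}$, the last determinant is
$$\det(u-D)\,\Big[(1+i\sigma^2\phi_1^TY\phi_1)(1+i\sigma^2\phi_2^TY\phi_2)+\sigma^4(\phi_1^TY\phi_2)^2\Big].$$
By Wick's rule, the bracket averages to $\mathcal J$. Hence
$$\mathbb E_V\frac{\det(w-H)}{\det(z-H)}=\mathbb E\Big[\mathcal J\prod_j\frac{u-d_j}{\sqrt{x_1-d_j}\,\sqrt{x_2-d_j}}\Big]. \tag{B.2}$$

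Apply $-N^{-1}\partial_w$ at $w=z$. The left side becomes $\mathbb E[m_N(z)\mid D]$. On the right, Gaussian integration by parts in $s_0$ inserts the factor $(u-z)/t$. This is (28) with $\omega=z$.

The integrand is entire in $u$. At fixed $x_1-x_2$, it is analytic in $(x_1+x_2)/2$ in the upper half-plane. It has Gaussian decay along both contours, so we may translate them to pass through any $\omega$ with $\operatorname{Im}\omega>0$.
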